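# Turing determinacy implies the classical regularity properties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZF that Turing determinacy implies that every set of reals has the Baire property, is universally measurable and has the perfect set property. It also implies that Hausdorff and packing measures are inner regular on all subsets of $\mathbb R^n$. No form of dependent choice is assumed. This answers questions of Sami and of Hamel, Horowitz and Shelah. It replaces strong Turing determinacy by Turing determinacy in the main theorems of Peng, Wu and Yu.

## 1. Introduction

*Turing determinacy* (TD) says that every set of Turing degrees contains a cone or is disjoint from a cone. *Strong Turing determinacy* (sTD) says that every set of reals that is cofinal in the Turing degrees contains a pointed perfect set. By Martin's argument, AD implies sTD, which implies TD. Woodin proved that TD implies AD under $\mathrm{DC}_{\mathbb R}+V=L(\mathbb R)$. The general implication is a well-known open problem; see [HHS].

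### Previous results

* TD implies that every uncountable set of reals has the cardinality of the continuum (Sami [Sa]). It also implies countable choice for sets of reals, $\mathrm{CC}_{\mathbb R}$ (Peng and Yu [PY]).
* TD implies dependent choice for relations whose sections have positive *inner* measure (Peng, Wu and Yu [PWY]).
* sTD implies Lebesgue measurability, the Baire property and the perfect set property ([PWY], where these results are credited to Woodin). It also implies that the Hausdorff and packing dimensions of any set of reals are approximated by those of its closed subsets, and that both dimensions are stable under $\omega_1$-unions [PWY].
* Under AD with dependent choice, Crone, Fishman and Jackson [CFJ] proved the Hausdorff dimension statements, with arbitrary wellordered unions.

Sami asked whether TD implies the perfect set property. Hamel, Horowitz and Shelah [HHS, Questions 3 and 4] asked the same for regularity properties in general. The problem is described in [PWY] as long-standing, even with DC.

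### New results

Write $\mathcal H^h$ for Hausdorff measure with a continuous, strictly increasing gauge $h$, where $h(0)=0$. Write $\mathcal P^\gamma$ for $\gamma$-dimensional packing measure, $\gamma>0$. Both are regarded as outer measures on $\mathbb R^n$.

**Main Theorem (ZF + TD).** *Let $Z,Z'$ be Polish spaces, let $\mu$ be a $\sigma$-finite Borel measure on $Z$, and let $\nu$ be $\mathcal H^h$ or $\mathcal P^\gamma$.*

**(a)** *Every subset of $Z$ has the Baire property and is $\mu$-measurable.*

**(b)** *Every uncountable subset of $Z$ contains a nonempty perfect set.*

**(c)** *Every $R\subseteq Z\times Z'$ is uniformized by a Borel function on a Borel set $D\subseteq\operatorname{dom}R$ with $\operatorname{dom}R\setminus D$ $\mu$-null. It is also uniformized by a continuous function on a $G_\delta$ set $D\subseteq\operatorname{dom}R$ with $\operatorname{dom}R\setminus D$ meager.*

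**(d)** *For every $A\subseteq\mathbb R^n$,*
$$\nu(A)=\sup\{\nu(K):K\subseteq A\text{ compact},\ \nu(K)<\infty\}.$$
*Hence the Hausdorff and packing dimensions of $A$ are the suprema of those of its compact subsets.*

**(e)** *Every wellordered union of $\nu$-null sets is $\nu$-null. Hence both dimensions are stable under wellordered unions of any length.*

**(f)** *If all vertical sections of $R\subseteq\mathbb R^2$ are non-null, or all are nonmeager, then there is a sequence $(x_k)$ with $(x_k,x_{k+1})\in R$ for all $k$.*

Besides weakening the hypothesis sTD of [PWY], this strengthens three conclusions. Dimension is replaced by exact measure, $\omega_1$ by any ordinal, and positive inner measure by positive outer measure.

The central result is Theorem 3.4, which gives the Baire property in a class of ccc topologies that includes the Hechler topology. Khomskii asked whether AD implies regularity for every $\sigma$-ideal whose associated forcing is proper. Ikegami [Ik] proved this from $\mathrm{DC}+\mathrm{AD}_{\mathbb R}$, and for suitably definable ideals from $\mathrm{DC}+\mathrm{AD}^+$. Theorem 3.4 answers the question for the meager ideals of our topologies, using only TD.

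We do not decide whether TD implies sTD, AD or $\mathrm{DC}_{\mathbb R}$.

### Method and credits

We attach to each degree $d$, in a Borel way, a countable set $g[d]$ of mutually generic points. Given $z$, every sufficiently generic countable set turns out to equal $g[d']$ for some $d'$ above $z$. If $A$ is everywhere nonmeager and $d$ is high enough, then $g[d]\cap A$ is such a set. So the degree-invariant statement "$g[d']\subseteq A$" holds cofinally, and TD applies to it.

The construction of $g$ uses the Kechris–Miller colouring of finite subsets of equivalence classes [KM, Lemma 7.3]. It resembles Marks's construction of Borel structures on the classes of a countable Borel equivalence relation [CK, §8]. Sections 4 and 5 use the idea from [PWY] of coding a point into the jump of an oracle with a lowness property. Lemma 5.2 is in the spirit of Terwijn and Zambella [TZ]. The topology in Section 5 is a variant of amoeba forcing, and the use of summable sequences follows Bartoszyński [Ba].

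## 2. Conventions

We work in ZF + TD. A *degree* is an $\equiv_T$-class $d\subseteq2^\omega$, and $d\ge z$ means that its members compute $z$. We use TD in this form: a property of degrees that holds cofinally holds on a cone.

By [PY], $\mathrm{CC}_{\mathbb R}$ holds. We use it without comment to choose countably many objects coded by reals, such as closed, Borel or analytic sets. In particular, countably many properties that each hold on a cone hold simultaneously on a cone. It also suffices for the elementary theory of Borel sets, analytic sets, category and finite Borel measures that we use from [Ke]. Our recursions need no dependent choice, since each takes the first suitable item from a fixed countable list.

"Borel" and "analytic" always refer to the Polish topology. We write $N_s$ for the cylinder determined by a finite sequence $s$. The Turing functionals are $\Phi_e$, and $W_e^x=\operatorname{dom}\Phi^x_e$. For a finite string $t$, a computation with oracle $z\oplus t$ diverges if it asks for a missing bit of $t$.

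For a Polish space $Z$, fix a base $(O_i)_{i\in\omega}$. The *code* $c(b)\in 2^\omega$ of $b\in Z$ is the characteristic function of $\{i:b\in O_i\}$.

Sections 4 and 5 use the following coding device. For $\eta,s,t\in2^{<\omega}$, write $s\sqsubset_\eta t$ if $t$ properly extends $s$ and
$$t(\langle n,j\rangle)=\eta(n)\quad\text{whenever } n<|\eta| \text{ and } |s|\le\langle n,j\rangle<|t|.$$
This relation is transitive, and $s\sqsubset_{\eta'}t$ implies $s\sqsubset_\eta t$ when $\eta\subseteq\eta'$. For $r\in2^\omega$,
$$\text{if } s_k\sqsubset_{r\restriction k}s_{k+1}\text{ for all }k\text{ and }y=\textstyle\bigcup_ks_k,\text{ then } r\le_Ty', \tag{2.1}$$
because $r(n)=\lim_jy(\langle n,j\rangle)$.

## 3. The Baire property

Let $X=\omega^\omega$.

**Definition 3.1.** A *tame base* is a family $([p])_{p\in P}$ of infinite closed subsets of $X$, indexed by a Polish space $P$, such that:

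1. every cylinder $N_s$ has the form $[p_s]$;
2. the set $\{(p,q):[p]\cap[q]\ne\emptyset\}$ is open in $P^2$, and on it there is a Borel operation $\wedge$ with $[p\wedge q]=[p]\cap[q]$.

The topology with this base is called *tame*. It refines the usual topology.

The usual topology is tame, with $P=\omega^{<\omega}$. So is the Hechler topology, with $P=\omega^{<\omega}\times\omega^\omega$ and
$$[s,f]=\{a\supset s:\ a(n)\ge f(n)\text{ for all }n\ge|s|\}.$$

Fix a tame base. In this section, topological terms refer to the tame topology and its powers unless stated otherwise. A *box* in $X^n$, for $1\le n\le\omega$, is a product of basic sets, all but finitely many of which equal $X$. Boxes are parametrized by $P^n$ for finite $n$, and by $\bigsqcup_mP^m$ for $n=\omega$. A set is *everywhere nonmeager* if its intersection with each box is nonmeager.

The next lemma is standard in ZFC. We check that it needs no further choice.

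**Lemma 3.2.** *Let $\Omega=X^n$, where $1\le n\le\omega$.*

1. *Every family of boxes has a countable subfamily whose union is dense in the union of the family.*
2. *Every comeager set contains a set $\bigcap_kU_k$, where each $U_k$ is a dense union of a sequence of boxes. The meager sets form a $\sigma$-ideal that contains no box.*
3. *For $A\subseteq\Omega$, let $U(A)$ be the union of the boxes in which $A$ is meager. Then $A\cap U(A)$ is meager.*
4. *An everywhere nonmeager analytic set is comeager.*

*Proof.* (1) Take a countable dense subset of the set of parameters of the family. This works because the parameters of the boxes that meet a given box form an open set.

(2) Given a sequence of nowhere dense sets, apply (1) to the boxes disjoint from each of them. This gives the first assertion. The resulting double sequences of boxes are coded by reals, so $\mathrm{CC}_{\mathbb R}$ gives closure under countable unions.

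Now start with any box. At step $k$, intersect the current box with the first listed box of $U_k$ that meets it. Then intersect it with the first product of cylinders of diameter at most $2^{-k}$ that meets it, using a fixed complete metric for the Polish topology. All these boxes are closed in the Polish topology, so they have a common point. That point lies in $\bigcap_kU_k$.

(3) By (1), $U(A)$ is the union of a nowhere dense set and countably many boxes in which $A$ is meager.

(4) Write the set as $Y=\bigcup_{\alpha\in\omega^\omega}\bigcap_kF_{\alpha\restriction k}$, with each $F_s$ closed in the Polish topology. Put
$$Y_s=\bigcup_{\alpha\supset s}\bigcap_kF_{\alpha\restriction k},\qquad D_s=\Omega\setminus U(Y_s).$$
Then $D_s$ is closed, $D_s\subseteq F_s$, and $D_\emptyset=\Omega$.

Each $M_s=D_s\setminus\bigcup_iD_{s^\frown i}$ is nowhere dense. For suppose it is dense in a box $B$. Then $B\subseteq D_s$, and each $B\cap D_{s^\frown i}$ is nowhere dense. By (3), each $B\cap Y_{s^\frown i}$ is meager. So $B\cap Y_s$ is meager, contradicting $B\subseteq D_s$.

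A point outside $\bigcup_sM_s$ lies in $\bigcap_kD_{\alpha\restriction k}$ for some $\alpha$, and hence in $Y$. ∎

**Lemma 3.3.** *There is a Borel map $g:2^\omega\to X$ with the following properties.*

* **(G1)** *If $V\subseteq X$ is nonempty and open, then $g[d]\cap V\neq\emptyset$ for a cone of $d$.*
* **(G2)** *If $1\le n<\omega$ and $U\subseteq X^n$ is dense and open, then for a cone of $d$, every $n$-tuple of distinct points of $g[d]$ lies in $U$.*

*Proof.* Let $\bar x=(x_0,\dots,x_{n-1})$ be a nonempty tuple of distinct, Turing equivalent reals. Let $m$ be least such that the strings $x_i\restriction m$ are distinct. Let $e_{ij}$ be least such that $\Phi_{e_{ij}}^{x_i}=x_j$. The *type* of $\bar x$ consists of the list of these strings and the matrix of these indices. There are countably many types.

Each real $x$ occurs in at most one tuple of a given type. Indeed, $x\restriction m$ determines its position $i$, and the tuple must then be $(\Phi^x_{e_{ij}})_{j<n}$. This also shows that the set of reals occurring in a tuple of a given type is Borel, and that the tuple is a Borel function of the real.

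Fix Borel surjections $\rho:2^\omega\to P$ and $\rho_n:2^\omega\to(P^n)^\omega$. Let $(\theta_k,e_k)_{k\in\omega}$ list all pairs consisting of a type and an index. We define Borel maps $\pi_k:2^\omega\to P$ with $[\pi_{k+1}(x)]\subseteq[\pi_k(x)]$. Start with
$$\pi_0(u\oplus y)=\rho(u).$$

Given $\pi_k$, consider each tuple $\bar x$ of type $\theta_k$ such that $u=\Phi_{e_k}^{x_0}$ belongs to $2^\omega$. Let $n$ be its length, and write $\rho_n(u)=(\bar q^{\,j})_{j\in\omega}$. If some $j$ satisfies
$$[q^j_i]\cap[\pi_k(x_i)]\ne\emptyset\quad\text{for all }i<n,$$
take the least such $j$ and set $\pi'_k(x_i)=\pi_k(x_i)\wedge q_i^j$ for $i<n$. At all other reals, set $\pi_k'(x)=\pi_k(x)$. Distinct tuples of type $\theta_k$ are disjoint, so $\pi'_k$ is well defined and Borel.

Then put $\pi_{k+1}(x)=\pi_k'(x)\wedge p_s$, where $s$ is the first sequence of length $k+1$ such that $N_s$ meets $[\pi_k'(x)]$.

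Let $g(x)$ be the unique point of $\bigcap_k[\pi_k(x)]$. Its initial segments are the sequences $s$ just chosen, so $g$ is Borel.

For (G1), choose $u$ with $[\rho(u)]\subseteq V$. If $d\ge u$ and $y\in d$, then $u\oplus y\in d$ and $g(u\oplus y)\in V$.

For (G2), use Lemma 3.2(1) to choose $u$ such that the boxes listed by $\rho_n(u)$ are contained in $U$ and have dense union. Let $d\ge u$, and let $\bar x$ be an $n$-tuple of distinct members of $d$. For some $k$, the type of $\bar x$ is $\theta_k$ and $\Phi_{e_k}^{x_0}=u$. By density, a suitable $j$ exists at stage $k$. Hence $(g(x_i))_{i<n}\in U$. ∎

**Theorem 3.4.** *Every subset of $X$ has the Baire property in every tame topology.*

*Proof.* Take $g$ from Lemma 3.3. For $z\in2^\omega$ define
$$G_z=\{g(x):x\ge_Tz\},\qquad Y_z=\{\bar a\in X^\omega:\ \operatorname{ran}\bar a=g[d]\text{ for some }d\ge z\}.$$
Both sets are analytic. For $Y_z$, quantify over one $x\in d$; quantifiers over $d$ then become quantifiers over indices.

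By (G1) and the case $n=1$ of (G2), $G_z$ meets every comeager set inside every box. By Lemma 3.2(4), **$G_z$ is comeager.**

*Claim 1. If $A\subseteq X$ is everywhere nonmeager and $V$ is nonempty and open, then $g[d]\cap A\cap V$ is infinite for a cone of $d$.*

The set $A\cap V$ meets every $G_z$. So $g[d]\cap A\cap V\ne\emptyset$ cofinally, and by TD on a cone. Since $V$ is infinite and the space is Hausdorff, $V$ contains $k$ disjoint nonempty open sets for each $k$. Thus, for each $k$, the intersection has at least $k$ points on a cone. Intersecting these cones proves the claim.

*Claim 2. Let $A\subseteq X$ be everywhere nonmeager, let $C\subseteq X^\omega$ be comeager, and let $B\subseteq X^\omega$ be a box. For a cone of $d$, there is $\bar a\in B\cap C$ with $\operatorname{ran}\bar a=g[d]\cap A$.*

Take $\bigcap_kU_k\subseteq C$, where each $U_k$ is a dense union of a listed sequence of boxes. The projection $U_{k,n}$ of $U_k$ to the first $n$ coordinates is dense and open in $X^n$. By Claim 1 and (G2), for a cone of $d$ the countable set $\sigma=g[d]\cap A$ has two properties:

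* (i) $\sigma$ has infinite intersection with every factor of $B$ and of every listed box;
* (ii) for all $k$ and all $n\ge1$, every $n$-tuple of distinct points of $\sigma$ lies in $U_{k,n}$.

Fix such a $d$ and an enumeration of $\sigma$. Say that a finite sequence *secures* a box if all its infinite extensions lie in that box. Suppose a finite injective sequence from $\sigma$ is an initial segment of a point of $B$, or of a listed box. By (i), it extends to a finite injective sequence from $\sigma$ that secures that box.

Begin by securing $B$. At step $k$, append the first unused element of $\sigma$. By (ii), the resulting sequence is an initial segment of a point of some listed box of $U_k$. Extend it to secure the first such box. The union of these sequences enumerates $\sigma$ and lies in $B\cap\bigcap_kU_k$. This proves Claim 2.

Apply Claim 2 with $A=X$, taking $d\ge z$. It shows that $Y_z$ is everywhere nonmeager. By Lemma 3.2(4), **$Y_z$ is comeager.**

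Now let $A$ be any everywhere nonmeager set, and let $z$ be arbitrary. Apply Claim 2 with $C=Y_z$. For some $d$, the set $g[d]\cap A$ has an enumeration in $Y_z$. So there is $d'\ge z$ with
$$g[d']=g[d]\cap A\subseteq A.$$
Thus $\{d':g[d']\subseteq A\}$ is cofinal. By TD it contains the cone above some $w$. Then $G_w\subseteq A$, so $A$ is comeager.

Finally, let $A\subseteq X$ be arbitrary. The set $A\cup U(A)$ is everywhere nonmeager, hence comeager. The set $A\cap U(A)$ is meager. So $A$ differs from the closed set $X\setminus U(A)$ by a meager set. ∎

**Corollary 3.5.** *For every tame topology and every function $F$ from $X$ to a Polish space $Z$, there is a comeager Borel set $C$ such that $F\restriction C$ is Borel.*

*Proof.* By Theorem 3.4 and Lemma 3.2(1), each $F^{-1}(O_i)$ agrees with a countable union of basic sets outside a meager set. By Lemma 3.2(2), some comeager Borel set avoids all these meager sets. ∎

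## 4. Covering by closed sets

**Theorem 4.1.** *Let $\mathcal F$ be any family of closed subsets of a Polish space $Z$. If $A\subseteq Z$ cannot be covered by countably many members of $\mathcal F$, then $A$ has an analytic subset that cannot be so covered.*

*Proof.* Call a set *small* if it is contained in a member of $\mathcal F$. Put
$$K_e^x=Z\setminus\bigcup\{O_i:i\in W_e^x\}.$$
Say that $b\in Z$ *escapes* $x$ if $b$ belongs to no small $K^x_e$. This depends only on $b$ and the degree of $x$.

**Step 1.** *There is $w$ such that for every $x\ge_Tw$, some $b\in A$ escapes $x$ and satisfies $c(b)\le_Tx'$.*

By TD it suffices to find one such $x$ above a given $z$. By the hypothesis on $A$, some $b\in A$ escapes $z$. Put $r=c(b)$ and $s_0=\emptyset$.

Given $s_k$, ask whether there is $t$ with $s_k\sqsubset_{r\restriction k}t$ and $b\in O_i$ for some $i\in W_k^{z\oplus t}$. If so, let $s_{k+1}$ be the first such $t$. Otherwise let $s_{k+1}$ be the first $t$ with $s_k\sqsubset_{r\restriction k}t$. Put $x=z\oplus\bigcup_ks_k$. By (2.1), $c(b)\le_Tx'$.

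If the answer at stage $k$ was yes, then $b\notin K_k^x$. If it was no, consider
$$W=\bigcup\{W_k^{z\oplus t}:s_k\sqsubset_{r\restriction k}t\}.$$
This set is c.e. in $z$ and contains $W_k^x$. The closed set $Z\setminus\bigcup_{i\in W}O_i$ contains $b$. Since $b$ escapes $z$, that set is not small, so its superset $K_k^x$ is not small either. Hence $b$ escapes $x$.

**Step 2.** *Construction of the analytic set.*

Let $S\subseteq2^\omega$ be the countable set of reals arithmetical in $w$, with the discrete topology. The space $\Omega=\{x\in S^\omega:x(0)=w\}$ is homeomorphic to $\omega^\omega$. When a sequence of reals is used as an oracle, we identify it with its join.

Let $\Omega_e$ be the set of $x\in\Omega$ such that $\Phi_e^{x'}$ is the code of a point of $A$ that escapes $x$. By Step 1, these sets cover $\Omega$. By Theorem 3.4 for the usual topology, some $\Omega_e$ contains a dense $G_\delta$ subset $G$ of a cylinder $N_p\subseteq\Omega$.

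For $x\in G$, let $f(x)$ be the point coded by $\Phi_e^{x'}$. Then $f$ is Borel, so $f[G]$ is an analytic subset of $A$.

Suppose that countably many members of $\mathcal F$ cover $f[G]$. Then there are $q\supseteq p$ and $F\in\mathcal F$ such that $f(x)\in F$ for comeagerly many $x\in N_q$. Put
$$J=\{i:f^{-1}(O_i)\cap N_q\text{ is meager}\},\qquad K=Z\setminus\bigcup_{i\in J}O_i.$$
Then $K\subseteq F$, so $K$ is small. Also $f(x)\in K$ for comeagerly many $x\in N_q$.

We claim that $J\in S$. The relation $\Phi_e^{x'}(i)=1$ is $\Sigma^0_2$. Write it as $x\in\bigcup_mC_{i,m}$, where the $C_{i,m}$ are uniformly $\Pi^0_1$ subsets of the compact space $(2^\omega)^\omega$. Each $C_{i,m}\cap\Omega$ is closed in $\Omega$. Therefore $i\notin J$ if and only if $N_r\subseteq C_{i,m}$ for some $m$ and some $r\in S^{<\omega}$ extending $q$. Since $S$ is dense in $2^\omega$, this inclusion is equivalent to $\{r\}\times(2^\omega)^\omega\subseteq C_{i,m}$.

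For $l\ge|q|$, the sets
$$D_{i,m,l}=\{r\in(2^\omega)^l:\ r\supseteq q\ \text{ and }\ \{r\}\times(2^\omega)^\omega\subseteq C_{i,m}\}$$
are uniformly $\Pi^0_1(q)$. If one is nonempty, it has a $q'$-computable member, and that member lies in $S^l$. Thus
$$i\notin J\iff\exists m\,\exists l\ge|q|\ \ D_{i,m,l}\neq\emptyset .$$
By compactness, the right side is $\Sigma^0_2(q)$. Since $q$ is arithmetical in $w$, the claim follows.

Comeagerly many $x\in N_q$ therefore have $J$ as a coordinate. Choose such an $x\in G$ with $f(x)\in K$. Since $J\le_Tx$, the small set $K$ equals $K^x_k$ for some $k$. This contradicts the fact that $f(x)$ escapes $x$. ∎

## 5. Covering by summable families

Let $\ell$ be the set of $u:\omega\to[0,\infty)$ with $\|u\|=\sum_iu(i)<\infty$. Write $u\le v$ for pointwise domination, and $u\le^*v$ for domination at all but finitely many places. Every sequence $(u_e)$ in $\ell$ has a $\le^*$-upper bound in $\ell$: take a tail of each $u_e$ of norm at most $2^{-e}$, and add these tails.

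Let $Q_n$ be the countably infinite set of finitely supported, rational-valued $u\in\ell$ with $\|u\|\le2^{-n}$. Using fixed bijections, identify $X$ with $\prod_nQ_n$. For $a\in X$ put
$$v_a=\sum_na(n)\in\ell .$$

**Lemma 5.1.** *There is a tame topology on $X$ in which $\{a:u\le^*v_a\}$ is comeager for every $u\in\ell$.*

*Proof.* Let $P$ be the set of triples $(s,k,f)\in\omega^{<\omega}\times\omega\times X$ such that $\|f(n)\|\le k4^{-n}$ for all $n$. This is a closed subset of a Polish space. Put
$$[s,k,f]=\{a\supset s:\ a(n)\ge f(n)\text{ for all }n\ge|s|\}.$$
This set is closed and nonempty. It is infinite because $\|f(n)\|<2^{-n}$ for large $n$. Also $[s,0,0]=N_s$.

Suppose $|s|\le|t|$. The sets $[s,k,f]$ and $[t,l,f']$ meet exactly when:

* $s\subseteq t$, and $t(n)\ge f(n)$ for $|s|\le n<|t|$; and
* $\|\max(f(n),f'(n))\|\le2^{-n}$ for all $n\ge|t|$.

The last inequality is automatic once $2^n\ge k+l$. So the condition is clopen in $P^2$. When it holds, the intersection is $[t,k+l,f'']$, where $f''(n)=0$ for $n<|t|$ and $f''(n)=\max(f(n),f'(n))$ otherwise. Thus the base is tame.

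Given $u\in\ell$, increase it so that it is rational-valued. Choose $i_0<i_1<\cdots$ with $\sum_{i\ge i_n}u(i)\le4^{-n}$. Let $f(n)$ agree with $u$ on $[i_n,i_{n+1})$ and vanish elsewhere.

Every $a$ in the open set $\bigcup_t[t,1,f]$ satisfies $u\le^*v_a$. This open set is dense. Indeed, $[s,k,f']$ meets $[t,1,f]$ whenever $t\supseteq s$ is an initial segment of a point of $[s,k,f']$ and $2^{|t|}\ge k+1$. ∎

**Lemma 5.2.** *For every $z\in2^\omega$ there is $u\in\ell$ with the following property. For every $r\in2^\omega$ there is $y\in2^\omega$ such that $r\le_Ty'$, and $v_a\le^*u$ for all $a\in X$ with $a\le_Tz\oplus y$.*

*Proof.* For $e\in\omega$ and $t\in2^{<\omega}$, let $m\le|t|$ be largest such that $\Phi_e^{z\oplus t}(n)$ converges for all $n<m$. Read the $n$th output as an element of $Q_n$, and let $\Psi_e(t)\in\ell$ be the sum of these $m$ outputs. Then $\|\Psi_e(t)\|\le2$, and $s\subseteq t$ implies $\Psi_e(s)\le\Psi_e(t)$. If $a=\Phi_e^{z\oplus y}$ is total, then $v_a=\sup_k\Psi_e(y\restriction k)$.

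Put $M_k(t)=\sum_{e\le k}\|\Psi_e(t)\|$. Define strings $t_\eta$, for $\eta\in2^{<\omega}$, by recursion on $k=|\eta|$. Let $s=t_{\eta\restriction(k-1)}$, or $s=\emptyset$ if $k=0$. Let $t_\eta$ be the first $t$ such that $s\sqsubset_\eta t$ and
$$M_k(t)>\sup\{M_k(t'):s\sqsubset_\eta t'\}-4^{-k}.$$

For $i<2$, the string $t_{\eta^\frown i}$ extends $t_\eta$ and also satisfies $s\sqsubset_\eta t_{\eta^\frown i}$. Hence
$$\|\Psi_e(t_{\eta^\frown i})-\Psi_e(t_\eta)\|\le4^{-|\eta|}\qquad\text{for } e\le|\eta|.$$
Since $\sum_k2^{k+1}4^{-k}<\infty$, the following sum of nonnegative terms belongs to $\ell$:
$$u_e=\sum_{|\eta|=e}\Psi_e(t_\eta)+\sum_{|\eta|\ge e}\ \sum_{i<2}\bigl(\Psi_e(t_{\eta^\frown i})-\Psi_e(t_\eta)\bigr).$$
Let $u$ be a $\le^*$-upper bound for all the $u_e$.

Given $r$, put $y=\bigcup_kt_{r\restriction k}$. By (2.1), $r\le_Ty'$. If $a=\Phi_e^{z\oplus y}$, then telescoping along $r$ gives $v_a\le u_e\le^*u$. ∎

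**Theorem 5.3.** *Let $(E_u)_{u\in\ell}$ be any family of subsets of a Polish space $Z$ such that $u\le^*v$ implies $E_u\subseteq E_v$. If $A\subseteq Z$ is contained in no $E_u$, then $A$ has an analytic subset that is contained in no $E_u$.*

*Proof.* Consider the following degree-invariant property of $x$:

> There is $b\in A$ such that $c(b)\le_Tx'$ and $b\notin E_{v_a}$ for all $a\in X$ with $a\le_Tx$.

This property holds cofinally. Given $z$, take $u$ from Lemma 5.2 and choose $b\in A\setminus E_u$. Apply the lemma to $r=c(b)$, and put $x=z\oplus y$. By TD, the property holds for all $x$ above some $w$.

For $a\in X$, let $\hat a\in2^\omega$ code the graph of $a$. Take the least $e$ such that $\Phi_e^{(w\oplus\hat a)'}$ is the code of a point of $A\setminus E_{v_a}$, and call this point $F(a)$. This defines a function $F:X\to A$.

Apply Corollary 3.5 to the topology of Lemma 5.1. We obtain a comeager Borel set $C$ on which $F$ is Borel. So $F[C]$ is an analytic subset of $A$.

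For any $u\in\ell$, there is $a\in C$ with $u\le^*v_a$. Then $F(a)\notin E_{v_a}$ and $E_u\subseteq E_{v_a}$. Hence $F[C]\not\subseteq E_u$. ∎

**Corollary 5.4.** *Let $(B_i)_{i\in\omega}$ be subsets of a Polish space, with weights $w_i\in[0,\infty)$. Call a set* negligible *if it is covered by subfamilies of arbitrarily small total weight. Then every non-negligible set has a non-negligible analytic subset.*

*Proof.* Index the coordinates of $\ell$ by $\omega\times\omega$. Put $I_u=\{(k,i):u(k,i)\ge w_i\}$. Let $E_u$ be the set of points that lie in $B_i$ for infinitely many pairs $(k,i)\in I_u$. This family is monotone under $\le^*$. Each $E_u$ is negligible, because $\sum_{(k,i)\in I_u}w_i\le\|u\|$.

Conversely, let $N$ be negligible. For each $k$ choose a cover $(B_i)_{i\in J_k}$ of $N$ with weight at most $2^{-k}$. Put $u(k,i)=w_i$ if $i\in J_k$, and $u(k,i)=0$ otherwise. Then $u\in\ell$ and $N\subseteq E_u$. Now apply Theorem 5.3. ∎

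## 6. Proof of the Main Theorem

**Parts (a) and (c).** Replacing $\mu$ by an equivalent measure, we may assume that it is finite. Let $\mathcal I$ be the meager ideal or the $\mu$-null ideal on $Z$. We first show:

$(*)$ If $R\subseteq Z\times Z'$ and $\operatorname{dom}R\notin\mathcal I$, then $R$ has an analytic subset whose domain is not in $\mathcal I$.

For category, apply Theorem 4.1 to the sets $N\times Z'$ with $N$ closed and nowhere dense.

For measure, let $(B_i)$ list the countable algebra generated by the base of $Z$. Apply Corollary 5.4 to the sets $B_i\times Z'$, with weights $\mu(B_i)$. Every open set is a disjoint union of members of this algebra. So, by outer regularity, a relation is negligible exactly when its domain is null. This proves $(*)$.

Now fix $R$. For measure, choose analytic sets $R_i\subseteq R$ such that $\mu(\operatorname{dom}R_i)$ tends to the supremum over all analytic subsets of $R$. For category, choose an analytic $R_i\subseteq R$ with domain comeager in $O_i$ whenever one exists, and put $R_i=\emptyset$ otherwise.

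Let $R^*=\bigcup_iR_i$. Then $\operatorname{dom}R\setminus\operatorname{dom}R^*\in\mathcal I$. Otherwise $(*)$, applied to the part of $R$ over this difference, would contradict the choice of the $R_i$.

So $\operatorname{dom}R$ differs from an analytic set by a member of $\mathcal I$. Every subset of $Z$ is the domain of a relation, which proves (a).

By the Jankov–von Neumann theorem [Ke, 18.1], $R^*$ has a uniformizing function measurable for the $\sigma$-algebra generated by the analytic sets. Such a function is Borel off a null set and continuous off a meager set. This proves (c).

**Part (b).** Apply Theorem 4.1 to the family of singletons. An uncountable set then has an uncountable analytic subset, and hence a nonempty perfect subset.

**Part (d).** We use two classical theorems about an analytic set $B\subseteq\mathbb R^n$.

* If $\mathcal H^h(B)>0$, then $B$ contains a compact $K$ with $0<\mathcal H^h(K)<\infty$ (Besicovitch and Davies [Da]; see [Ho] for general gauges).
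* If $\mathcal P^\gamma(B)=\infty$, then $B$ contains a compact $K$ with $0<\mathcal P^\gamma(K)<\infty$ (Joyce and Preiss [JP]).

These ZFC theorems transfer to our setting by Shoenfield absoluteness. Let $z$ code $B$ and $h$ or $\gamma$. Each hypothesis says that all suitable coded families of open or closed sets fail to cover $B$. It is therefore $\Pi^1_2(z)$ and holds in $L[z]$. There we obtain $K$ and rationals $0<\alpha<\beta$ with $\alpha\le\nu(K)<\beta$. The statements $K\subseteq B$ and $\nu(K)\ge\alpha$ are $\Pi^1_2$ in the codes, and $\nu(K)<\beta$ is $\Sigma^1_2$. So all three hold in $V$.

We now show:

$(**)$ Every $A\subseteq\mathbb R^n$ with $\nu(A)>0$ contains a compact $K$ with $0<\nu(K)<\infty$.

For $\nu=\mathcal H^h$, give each dyadic cube $Q$ the weight $h(\operatorname{diam}Q)$. A set of diameter $\delta>0$ is covered by dyadic cubes of diameter at most $\delta$, whose number is bounded in terms of $n$ alone. Conversely, a cover of weight less than $h(\delta)$ uses only cubes of diameter less than $\delta$. So the negligible sets are exactly the $\mathcal H^h$-null sets. Apply Corollary 5.4 and then the first classical theorem.

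For $\nu=\mathcal P^\gamma$, recall that
$$\mathcal P^\gamma(A)=\inf\Bigl\{\sum_i\mathcal P_0^\gamma(A_i):A\subseteq\bigcup_iA_i\Bigr\},$$
where the packing premeasure $\mathcal P^\gamma_0$ is unchanged by taking closures. Let $\mathcal F$ be the family of closed sets of finite premeasure. There are two cases.

* Countably many members of $\mathcal F$ cover $A$. Then $\nu(A\cap F)>0$ for some $F\in\mathcal F$. The restriction of $\nu$ to Borel subsets of $F$ is a finite measure. By (a) and inner regularity, $A\cap F$ contains a compact set of positive finite measure.
* There is no such cover. Then Theorem 4.1 gives an analytic $B\subseteq A$ with no such cover. So $\nu(B)=\infty$, and the second classical theorem applies.

This proves $(**)$.

Let $\beta$ be the supremum in (d). Clearly $\beta\le\nu(A)$, so we may assume $\beta<\infty$. Choose increasing compact sets $K_j\subseteq A$ of finite measure with $\nu(K_j)\to\beta$. Their union $F$ has measure $\beta$.

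If $\nu(A\setminus F)>0$, then $(**)$ gives a compact $K\subseteq A\setminus F$ with $\beta<\nu(K\cup K_j)<\infty$ for large $j$. This is impossible, so $\nu(A)=\beta$. The dimension statement follows by applying this at each positive exponent below the dimension of $A$.

**Part (e).** We use the standard Fubini argument. Suppose that each $A_\alpha$ is $\nu$-null but $\bigcup_{\alpha<\kappa}A_\alpha$ is not. By $(**)$, the union contains a compact $K$ on which $\nu$ induces a nonzero finite Borel measure $\mu_K$. By (a), each $A_\alpha\cap K$ is $\mu_K$-measurable, and hence $\mu_K$-null.

Let $\lambda$ be least such that $T=K\cap\bigcup_{\alpha<\lambda}A_\alpha$ is not $\mu_K$-null. Then $\lambda$ is a limit ordinal. For $b\in T$, let $\operatorname{rk}(b)$ be the least $\alpha$ with $b\in A_\alpha$. The set
$$H=\{(b,b')\in T^2:\operatorname{rk}(b)\le\operatorname{rk}(b')\}$$
is $\mu_K\times\mu_K$-measurable by (a). Its section at each $b'$ is null by the minimality of $\lambda$. So $H$ and its reflection are both null. They cover $T^2$, a contradiction.

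The dimension statement follows by applying this at each exponent above the supremum of the dimensions of the $A_\alpha$.

**Part (f).** Put
$$R'=\{(x,y):\forall q\in\mathbb Q\ \exists q'\in\mathbb Q\ \ (x+q,\,y+q')\in R\}.$$
By (a) and the zero–one law for rational translations, every vertical section of $R'$ is conull (respectively, comeager). By (a) and Fubini's theorem (respectively, the Kuratowski–Ulam theorem), so is $R'$.

Hence some sequence $(y_k)$ satisfies $(y_k,y_{k+1})\in R'$ for all $k$. Indeed, such sequences are conull for the product Gaussian measure (respectively, comeager) in $\mathbb R^\omega$. Put $q_0=0$, and let $q_{k+1}$ be the first rational such that $(y_k+q_k,\,y_{k+1}+q_{k+1})\in R$. Then $x_k=y_k+q_k$ is the required sequence. ∎

## 7. Two further consequences

1. By [PWY, §5.3], $\mathrm{DC}_{\mathbb R}$ and Lebesgue measurability of all sets imply that the lexicographic order on $2^\omega$ embeds into every linear order on $\mathbb R$. By (a), this basis theorem holds in $\mathrm{ZF}+\mathrm{TD}+\mathrm{DC}_{\mathbb R}$.

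2. Lutz and Siskind [LS] proved Part 1 of Martin's conjecture for order-preserving functions from $\mathrm{AD}+\mathrm{DC}_{\mathbb R}$. A recent preprint of Yu [Yu, Theorem 1.2] derives it from $\mathrm{CC}_{\mathbb R}$, the perfect set property, and continuous uniformization of total relations on comeager $G_\delta$ sets. Combining that result with (b) and (c), ZF + TD proves that every order-preserving map of the Turing degrees is constant on a cone or above the identity on a cone.
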